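# Nonlinear stability of small solitary gravity water waves in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small solitary waves of the free-surface Euler equations, with gravity and no surface tension, are conditionally orbitally and asymptotically stable in the energy norm. The result covers two-dimensional waves, waves in a periodic channel, and line solitary waves in three dimensions. The perturbation need not be localized. The condition is an upper bound on the curvature of the surface and on the velocity gradient. A perturbation of size $\delta$ remains $O(\delta)$, modulo modulation of the crest, for as long as the solution exists and these two quantities stay below a multiple of $\delta^{-1/5}$.

## 1. Introduction

Let $X=(x,y)\in\mathcal X=\mathbb R\times\mathbb Y$, where $\mathbb Y$ is $\mathbb R$ or a circle. Two-dimensional flows are the $y$-independent flows with $\mathbb Y$ a circle. With unit depth and gravity, the fluid occupies $\Omega_t=\{-1<z<\zeta(t,X)\}$, and
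$$
\Delta\phi=0\ \text{in }\Omega_t,\qquad \phi_z=0\ \text{at }z=-1,\qquad \zeta_t=V\cdot N,\quad P=0\ \text{at }z=\zeta. \tag{1}
$$
Here $V=\nabla\phi$, $N=(-\nabla\zeta,1)$ and $P=-\phi_t-\frac12|V|^2-z$. For $c>1$ close to $1$ there is a solitary wave $\zeta_c(x-ct)$, $\Phi_c(x-ct,z)$ [Be].

### Previous results

For (1), only linear stability of these waves was known. Pego and Sun [PS] proved it in two dimensions, and Rousset and Sun [RS] in three. Both papers state nonlinear stability as an open problem.

With surface tension, Mielke [Mi], Buffoni [Bu], and Groves and Wahlén [GW] proved orbital stability conditional on existence and a priori bounds. Their variational method does not apply to (1), whose energy-momentum functional is strongly indefinite.

Nonlinear stability is known for semilinear models of (1): KdV [PW], KP-II [M1, M2], and the Benney–Luke equation in one dimension [MPQ] and, for polynomially localized perturbations, in two [MS]. For the ionic Euler–Poisson system, [RS2] proves transverse stability in three dimensions. On the line, [BCM] proves convergence to a solitary wave for solutions that are assumed to stay close to one.

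### The result

Fix $c_0=(1-\varepsilon^2)^{-1/2}$, and write $\zeta_0,\Phi_0$ for the wave of speed $c_0$. The potentials $\Phi_c$ are extended smoothly above the surface (§2.1).

A *solution* on $[0,T)$ has $\inf_X(1+\zeta)>0$, and $\zeta$ and $\nabla_X(\phi|_{z=\zeta})$ differ from those of this wave by elements of $C([0,T);H^6(\mathcal X))$. This regularity is used only to justify computations.

For small $q=(\theta,\sigma-c_0)$, put $n=(1+\theta^2)^{-1/2}$ and
$$
\zeta^q(\xi)=\zeta_{n\sigma}(n\xi),\qquad \Phi^q(\xi,z)=\Phi_{n\sigma}(n\xi,z),\qquad V^q=(\Phi^q_\xi,-\theta\Phi^q_\xi,\Phi^q_z).
$$
With $\xi=x-\sigma t-\theta y$, this is the solitary wave with crest $x=\sigma t+\theta y$.

Given functions $\gamma(t,y)$ and $\sigma(t,y)$, the *modulated wave* $\bar\zeta,\bar\Phi,\bar V$ is obtained by taking $\xi=x-\gamma$ and $q=(\gamma_y,\sigma-c_0)$. Set
$$
h=\zeta-\bar\zeta,\qquad W=V-\bar V,\qquad e=\tfrac12h^2+\tfrac12\int_{-1}^{\zeta}|W|^2dz .
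$$

**Theorem 1.** *There is $\varepsilon_0>0$ such that for $0<\varepsilon<\varepsilon_0$ there are $\delta_0,C,\mu>0$, depending only on $\varepsilon$ and $\mathbb Y$, with the following property. Let $(\zeta,\phi)$ be a solution of (1) on $[0,T)$, $T\le\infty$, and put*
$$
\delta=\|\zeta(0)-\zeta_0\|_{L^2(\mathcal X)}+\|V(0)-\nabla\Phi_0\|_{L^2(\Omega_0)} .
$$
*Suppose that for some $M\ge1$,*
$$
\|\nabla^2\zeta(t)\|_{L^\infty}+\|\nabla V(t)\|_{L^\infty(\Omega_t)}\le M\quad(0\le t<T),\qquad \delta\le\delta_0M^{-5}. \tag{H}
$$

*(i) Orbital stability. There are $\gamma,\sigma$, of class $C^1$ in $t$ and smooth in $y$, such that*
$$
\sup_{t<T}\Big(\int e\,dX+\|q\|_{H^1}^2\Big)+\int_0^T\!\Big(\int \operatorname{sech}(\mu\xi)\,e\,dX+\|(q_y,q_t,\gamma_t-\sigma)\|_{L^2}^2\Big)dt\le C\delta^2 .
$$

*(ii) Asymptotic stability. If $T=\infty$, then as $t\to\infty$,*
$$
\int_{\xi>-(c_0-1)t/8}e\,dX\to0,\qquad \|\gamma_t-\sigma\|_{L^\infty}\to0 .
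$$
*If $\mathbb Y=\mathbb R$, then $\|q\|_{L^\infty}\to0$. If $\mathbb Y$ is a circle, then $\gamma,\sigma$ are independent of $y$, and $\sigma(t)$ converges.*

The constant $C$ is independent of $M$ and $T$. Since $M$ may be arbitrarily large, (H) does not assume that the solution stays near the wave. Equivalently, every solution obeys (i) until it ceases to exist or the norms in (H) reach $(\delta_0/\delta)^{1/5}$.

We do not prove global regularity. The theorem is conditional in the same sense as the results with surface tension cited above.

### Method

We use an exact relative energy identity in Eulerian variables, in the spirit of Dafermos [Da]. It loses no derivatives. Combined with a sharp $L^2$ bound for the pressure, it gives monotonicity formulas of Martel–Merle type [MM].

These formulas control the local energy by an arbitrarily weak norm of $h$. We can therefore apply the linear theory in a negative Sobolev space, where all quasilinear terms are perturbative. This includes the advection terms that led to the localization assumption in [MS].

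The pairing of virial estimates with a cut-off linear estimate is also used in [BCM]. Band-limited modulation parameters, and an energy method for them, come from [M1, M2]. Here the structure needed for that method comes from the local conservation of energy.

## 2. The solitary wave and the linearized operator

**Conventions.** We write $\|\cdot\|$ for the $L^2$ norm on the natural domain, $|\cdot|_z$ for the $L^2$ norm in $z\in(-1,\zeta)$, and $V_X$ for the horizontal part of $V$.

The constants in $C_0$ and $O_0$ are absolute. Those in $C$, $O$ and $\lesssim$ may depend on $\varepsilon$ and $\mathbb Y$. They do not depend on $M$, $T$, or the parameters $\eta_0,R,\kappa$ introduced below.

### 2.1. The solitary wave

By [RS, Theorem 1.1] and [PS, Theorem 5.1], the wave depends smoothly on $c$, and there is an absolute $\hat\mu>0$ such that, with $\mu=\hat\mu\varepsilon$ and $c$ near $c_0$,
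$$
|\partial_x^j\zeta_c|+|\nabla^{j+1}\Phi_c|\le C_j\,\varepsilon^2e^{-2\mu|x|},\qquad j\ge0, \tag{2}
$$
with absolute $C_j$. All $c$-derivatives obey the same bounds with constants depending on $\varepsilon$.

The cited bounds concern the surface quantities $\zeta_c$ and $\psi_c=\Phi_c|_{z=\zeta_c}$. They pass to $\Phi_c$ by elliptic estimates for $\Phi_c-\psi_c$. We extend $\Phi_c-\psi_c$ above the surface by a Seeley extension in $z-\zeta_c(x)$. This preserves (2), and $\Delta\Phi_c$ vanishes to infinite order at the surface. We normalize $\Phi_c\to0$ as $x\to+\infty$.

Put
$$
E=\operatorname{sech}\mu\xi,\qquad E_+=\min(1,e^{-\mu\xi}),\qquad \alpha=\hat\alpha\varepsilon ,
$$
where $\hat\alpha\le\hat\mu/8$ is a small absolute constant, fixed before $\varepsilon_0$.

### 2.2. Linear stability

Let $v=c_0-\partial_x\Phi_0|_{z=\zeta_0}$, and let $\mathfrak a=1+v(v\zeta_0')'$ be the value of $-\partial_zP$ on the surface of the wave. Let $G$ be the Dirichlet–Neumann operator of $\Omega^*=\{-1<z<\zeta_0(x)\}$. In the good unknown [La], the linearized operator is
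$$
L(Z,\omega)=\big(\partial_x(vZ)+G\omega,\ v\partial_x\omega-\mathfrak aZ\big).
$$
Let $\mathbf X^s=e^{-\alpha x}(H^s\times H^{s+1/2})$. Let $L(\eta)$ be the operator at transverse frequency $\eta$, acting on the corresponding fibre of $\mathbf X^0$.

**Theorem RS** ([RS, Theorems 1.2, 1.4 and Corollary 1.5]). *Let $0<\hat\alpha<\sqrt3/4$. There is $K>0$ such that, for small $\varepsilon$ and $\eta_1=K\varepsilon^2$, the following holds. For $|\eta|\le\eta_1$, $L(\eta)$ has a rank-two spectral projection $\Pi(\eta)$, smooth in $\eta$. The associated eigenvalues are $\lambda(\eta)$ and $\lambda(-\eta)=\overline{\lambda(\eta)}$, where $\lambda$ is smooth and*
$$
\lambda(\eta)=i\lambda_1\eta-\lambda_2\eta^2+O(\eta^3),\qquad\lambda_1,\lambda_2>0 .
$$
*With $\Pi(\eta)=0$ for $|\eta|>\eta_1$, the semigroup $e^{tL(\eta)}(1-\Pi(\eta))$ decays exponentially, uniformly in $\eta$.*

In [RS] the decay is stated on $\mathbb R^2$. This gives it for almost every $\eta$, and then for every $\eta$ by continuity. We also need
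$$
\operatorname{Re}\lambda(\eta)<0\qquad(0<|\eta|\le\eta_1). \tag{3}
$$
Since (3) is not explicit in the cited statements, we prove it in the appendix.

Put $\Psi_1=-\partial_x\Phi_0$ and $\Psi_2=\partial_c\Phi_c|_{c_0}$, and
$$
g_1=(-\zeta_0',\Psi_1|_{\zeta_0}),\qquad g_2=(\partial_c\zeta_c|_{c_0},\Psi_2|_{\zeta_0}).
$$
Then $L(0)g_1=0$ and $L(0)g_2=g_1$, so $g_1,g_2$ span the range of $\Pi(0)$.

Let $\mathcal H(c)$ be the energy of the wave per unit width, and $\mathcal H'=\mathcal H'(c_0)$. Define
$$
\ell_0(Z,\omega)=c_0\int\big((c_0-v)Z-\zeta_0'\omega\big)dx .
$$
The identity $L(0)g_1=0$ and the symmetry of $G(0)$ give $\ell_0L(0)=0$. Also $\ell_0(g_1)=0$, and Green's formula gives $\ell_0(g_2)=\mathcal H'$. Since $L(0)$ is invertible on $\ker\Pi(0)$, $\ell_0$ vanishes there. As $\ell_0\neq0$, it follows that $\mathcal H'\ne0$. Put $\ell=\ell_0/\mathcal H'$.

For small $\eta$, $L(\eta)-L(0)$ is bounded, real, and analytic in $\eta^2$, and $\Pi(\eta)$ is a Riesz projection. Its range therefore has a real basis $g_j(\eta)=g_j+O(\eta^2)$, analytic in $\eta^2$, with $\ell(g_1(\eta))=0$ and $\ell(g_2(\eta))=1$.

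Let $\omega^\eta$ be the extension of $\omega$ that solves $\Delta_{x,z}\omega^\eta=\eta^2\omega^\eta$ with the Neumann condition at the bottom. Green's formula gives
$$
\ell_0\big(L(\eta)(Z,\omega)\big)=-c_0\eta^2\iint\Psi_1\omega^\eta\,dx\,dz .
$$
Hence the matrix of $L(\eta)$ in this basis is
$$
\mathcal A(\eta)=\begin{pmatrix}-n_0\eta^2+O(\eta^4)&1+O(\eta^2)\\-n_1\eta^2+O(\eta^4)&-n_2\eta^2+O(\eta^4)\end{pmatrix},\qquad n_j=\frac{c_0}{\mathcal H'}\iint\Psi_1\Psi_j\quad(j=1,2), \tag{4}
$$
for some real $n_0$. Its determinant and trace show that
$$
n_1=\lambda_1^2,\qquad n_0+n_2=2\lambda_2 . \tag{5}
$$

Let $\eta_0\in(0,\eta_1)$ be small, and let $\pi$ be the Fourier projection onto $|\eta|\le\eta_0$. On a circle, take $\eta_0$ so small that $\pi$ is the mean. On the range of $\pi$, every $H^j$ and $W^{j,\infty}$ norm is controlled by the $L^2$ norm, uniformly in $\eta_0$.

For $U\in\mathbf X^0$, define $a=a[U]=\pi a$ and $U^s$ by
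$$
\pi\,\Pi(D_y)U=g_1(D_y)a_1+g_2(D_y)a_2,\qquad U^s=U-\pi\,\Pi(D_y)U .
$$

**Lemma 2.** *We have $\|a[F]\|\lesssim\|F\|_{\mathbf X^{-5}}$. If $U\in L^\infty_t\mathbf X^0$ solves $U_t=LU+F$ on $[0,T']$, then*
$$
\|U^s\|_{L^2_t\mathbf X^{-20}}\le C(\eta_0)\big(\|U(0)\|_{\mathbf X^{-5}}+\|F\|_{L^2_t\mathbf X^{-5}}\big).
$$

*Proof.* Write $L=v\partial_x+L'$. Since $G$ has order one, $L':\mathbf X^s\to\mathbf X^{s-1/2}$. Because of the exponential weight, $\mathcal J=\langle D_y\rangle^{-1}\partial_x^{-1}v^{-1}$ maps $\mathbf X^s$ to $\mathbf X^{s+1}$. Moreover
$$
F=\langle D_y\rangle(L\mathcal JF-L'\mathcal JF).
$$
Let $S=\langle D_y\rangle(\lambda_*-L)$ with $\lambda_*$ large. For smooth $F$, this identity gives
$$
\|S^{-j}F\|_{\mathbf X^0}\lesssim\|S^{-(j-1)}\mathcal JF\|_{\mathbf X^0}+\|S^{-(j-1)}L'\mathcal JF\|_{\mathbf X^0}.
$$
By induction and density, $S^{-j}:\mathbf X^{-j/2}\to\mathbf X^0$. The first claim follows, since $S$ is bounded on the range of $\Pi(D_y)$.

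By Theorem RS and (3), the semigroup decays exponentially on the range of $1-\pi\Pi(D_y)$. Apply Duhamel's formula and Young's inequality to $S^{-10}U^s$, and use $S^{10}:\mathbf X^0\to\mathbf X^{-20}$. ∎

## 3. Modulation and the bootstrap assumption

Let $R\geq 1$ be large. Let $\chi(\xi)$ be a translate of a fixed smooth cutoff, equal to $1$ for $\xi\le R$ and to $0$ for $\xi\ge R+1$.

Put $\tilde\phi=\phi-\bar\Phi$. Let $k(t,y)$ be its mean over the rectangle $R<\xi<R+1$, $-1<z<-\frac12$. Define
$$
\phi^\sharp=\chi(\tilde\phi-k),\qquad w=(\chi h,\ \phi^\sharp|_{z=\zeta}),\qquad U=w+\tilde\gamma g_1+\tilde\sigma g_2 ,
$$
where $\tilde\gamma=\gamma-c_0t$ and $\tilde\sigma=\sigma-c_0$. We regard $w$ and $U$ as functions of $(t,\xi,y)$.

With $a=a[U]$ and $d=a-(\tilde\gamma,\tilde\sigma)$, we define the parameters by
$$
\tilde\gamma_t=\tilde\sigma+d_1,\qquad\tilde\sigma_t=d_2,\qquad\tilde\gamma(0)=\tilde\sigma(0)=0 . \tag{6}
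$$
This is an ordinary differential equation in $(\pi L^2)^2$. Indeed, $w\in e^{-\alpha\xi}L^2$ by the Poincaré and Hardy inequalities (see §6). It is continuous in $t$. It is Lipschitz in $(\tilde\gamma,\tilde\sigma)$ for small $q$, because $\nabla\zeta$ and $V$ are bounded and $e^{\alpha\xi}\chi\in L^2(\mathbb R)$. The solution of (6) therefore continues as long as the following quantity stays small:
$$
\mathcal N(t)=\|e^{1/2}\|+\|q\|+\|d\|.
$$
No bound on $\tilde\gamma$ is required.

Let $\kappa>0$ be small. **In §§4–7 we assume that $\mathcal N\le\kappa^6M^{-5}$ on $[0,T']$, where $T'<T$.** By (H) and the Gagliardo–Nirenberg inequalities,
$$
\|h\|_{W^{1,\infty}}\lesssim\|h\|^{1/3}M^{2/3},\qquad \|W\|_{L^\infty}\lesssim\|W\|^{2/5}M^{3/5}.
$$
The first bound makes $\Omega_t$ uniformly Lipschitz, which justifies the second. Hence
$$
M\big(\|h\|_{W^{1,\infty}}+\|W\|_{L^\infty}\big)\lesssim\kappa^2,\qquad |W|^2\big|_{z=\zeta}\lesssim\kappa\,e^{1/2}. \tag{7}
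$$
The last bound follows from $|W|^4|_{z=\zeta}\lesssim\int(|W|^4+|W|^3|W_z|)\,dz$.

Put
$$
m(t,y)=|q_y|+|q_{yy}|+|d|+|d_y| .
$$
Then $|q_t|+|\gamma_t-\sigma|\lesssim m\lesssim\kappa$ and $\|m\|\lesssim\|q_y\|+\|d\|$.

We use the weights
$$
\rho_1=\frac1{e^{-\alpha\xi}+e^{2\alpha\xi-3\alpha R}},\qquad \rho_2=e^{\alpha R}\operatorname{sech}\big(2\alpha(\xi-R)\big),\qquad p_j=\int_{-\infty}^\xi\rho_j^2 .
$$
Uniformly in $R$, we have $\rho_1\approx e^{\alpha\xi}$ for $\xi\le R+1$, and $\rho_1\approx\rho_2$ for $\xi\ge R$. Also $\rho_2\lesssim\rho_1$, $\rho_1\ge\frac12e^{-2\alpha|\xi|}$ and $p_j\lesssim e^{2\alpha R}$. Since $\mu\ge8\alpha$,
$$
(p_2+\rho_2^2)E\lesssim e^{-2\alpha R}e^{-4\alpha|\xi|},\qquad p_1E\le C_0\alpha^{-1}\rho_1^2 . \tag{8}
$$
Finally set
$$
I_j=\|\rho_je^{1/2}\|,\qquad D=I_1+\|m\|,\qquad \mathcal E=I_2+(\kappa+e^{-\alpha R})D,\qquad\delta'=e^{\alpha R}\delta .
$$
Note that $\mathcal E\lesssim D$. We write $[\![\cdot]\!]$ for the norm of $L^2(0,T')$. The aim is to bound $[\![D]\!]$ by a multiple of $\delta$.

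## 4. Relative energy and pressure

Let $\bar P=\sigma\bar V_1-\frac12|\bar V|^2-z$, which vanishes at $z=\bar\zeta$. If $q$ is constant and $\gamma_t=\sigma$, the modulated wave solves the momentum equation everywhere, and $\bar\Phi$ is harmonic for $z\le\bar\zeta$. The chain rule and (2) therefore give, for $z\le\max(\zeta,\bar\zeta)$,
$$
\begin{gathered}
\mathbf r:=\bar V_t+\bar V\cdot\nabla\bar V+\nabla(\bar P+z)=O(Em),\\
|\operatorname{div}\bar V|+|\Delta\bar V|+|\Delta(\sigma\bar V_1)|\lesssim E(m+\kappa|h|),\\
(\partial_t+\bar V\cdot\nabla)\bar P=O_0(\varepsilon^2E|z-\bar\zeta|)+O(Em),\\
|\bar V|+|\nabla\bar V|+|\partial_z\bar P+1|\le C_0\varepsilon^2E .
\end{gathered} \tag{9}
$$
Define
$$
\tilde e=\frac12\int_{-1}^\zeta|W|^2dz-\int_{\bar\zeta}^\zeta\bar P\,dz,\qquad
f=\int_{-1}^\zeta\big(\tfrac12|W|^2V_X+QW_X\big)dz-\int_{\bar\zeta}^\zeta\bar P\,\bar V_X\,dz ,
$$
where $Q=P-\bar P$. By (7) and (9),
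$$
\tilde e=(1+O_0(\varepsilon^2E))\,e,\qquad |f|\le|Q|_z|W|_z+(C_0\varepsilon^2E+C\kappa)\,e . \tag{10}
$$

**Lemma 3.** *We have $\tilde e_t+\operatorname{div}_Xf=\mathcal S$, where*
$$
|\mathcal S|\le C_0\varepsilon^2E\,e+CE(m+\kappa|h|)(e^{1/2}+|Q|_z).
$$

*Proof.* Subtracting the momentum equations gives $W_t+V\cdot\nabla W+W\cdot\nabla\bar V+\nabla Q=-\mathbf r$. Hence
$$
\partial_t\tfrac12|W|^2+\operatorname{div}\big(\tfrac12|W|^2V+QW\big)=-W\cdot(W\cdot\nabla)\bar V-\mathbf r\cdot W-Q\operatorname{div}\bar V .
$$
Integrate in $z$. Since $\zeta_t=V\cdot N$ and $Q=-\bar P$ on the surface, the only boundary term is $+\bar P\,W\cdot N$ on the right side.

On the other hand, Leibniz's rule and $\bar P|_{\bar\zeta}=0$ give
$$
-\partial_t\int_{\bar\zeta}^\zeta\bar P\,dz-\operatorname{div}_X\int_{\bar\zeta}^\zeta\bar P\bar V_X\,dz=-\bar P\,W\cdot N-\int_{\bar\zeta}^\zeta\big(\bar P_t+\operatorname{div}(\bar P\bar V)\big)dz .
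$$
The boundary terms cancel in the sum, and (9) bounds the rest. ∎

To estimate $Q$, flatten the domain to $\Sigma=\mathcal X\times(0,1)$ by $z=-1+(1+\zeta)s$. Let $\mathcal K_\zeta u$ be the harmonic extension of surface data $u$, with the Neumann condition at the bottom, viewed on $\Sigma$. Call a weight $\rho(X)>0$ *slow* if $|\nabla\log\rho|+|\nabla^2\log\rho|$ is below a small absolute constant.

**Lemma 4.** *Let $\rho$ be slow. For the flat surface,*
$$
\|\rho\mathcal K_0u\|\le C_0\|\rho u\|_{H^{-1/2}},\qquad \|\rho\mathcal K_0u\|^2\le\|\rho u\|^2+\tfrac12\int_\Sigma|\Delta\rho^2|\,(\mathcal K_0u)^2 . \tag{11}
$$
*Suppose that $\|\zeta^i\|_{W^{1,\infty}}\le\frac14$ and $\|\nabla^2\zeta^i\|_{L^\infty}\le M$ for $i=1,2$. Suppose also that $|\zeta^1-\zeta^2|+|\nabla(\zeta^1-\zeta^2)|\le b\le1$ with $b$ slow. Then*
$$
\|\rho(\mathcal K_{\zeta^1}-\mathcal K_{\zeta^2})u\|\le C_0M^{1/2}\|\rho\,b^{1/2}u\| . \tag{12}
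$$

*Proof.* On $\Sigma$, Laplace's equation becomes $\operatorname{div}(A_i\nabla\,\cdot)=0$, where
$$
A_i=\begin{pmatrix}(1+\zeta^i)\,\mathrm{Id}&-s\nabla\zeta^i\\-s(\nabla\zeta^i)^T&(1+s^2|\nabla\zeta^i|^2)/(1+\zeta^i)\end{pmatrix}.
$$
For $\|g\|_{L^2(\Sigma)}=1$, solve $\operatorname{div}(A_i\nabla\Gamma_i)=\rho g$ with $\Gamma_i|_{s=1}=0$ and $\partial_s\Gamma_i|_{s=0}=0$. Then
$$
\int_\Sigma\rho g\,\mathcal K_{\zeta^i}u=\int_{\mathcal X}u\,(A_i)_{33}\,\partial_s\Gamma_i\big|_{s=1}.
$$
Poincaré's inequality in $s$ makes the energy estimate valid with slow weights. Together with difference quotients, it gives
$$
\|\rho^{-1}\Gamma_i\|_{H^1}\le C_0,\qquad\|\rho^{-1}\nabla^2\Gamma_i\|\le C_0M,\qquad\|(\rho b)^{-1}\nabla(\Gamma_1-\Gamma_2)\|\le C_0 .
$$
The last bound uses $\operatorname{div}(A_1\nabla(\Gamma_1-\Gamma_2))=\operatorname{div}((A_2-A_1)\nabla\Gamma_2)$.

For the flat surface, the trace of $\rho^{-1}\partial_s\Gamma$ is thus bounded in $H^{1/2}$. This proves the first inequality in (11).

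The one-dimensional trace inequality $|F(1)|^2\le C_0\|F\|_{L^2_s}\|F\|_{H^1_s}$ bounds the $L^2$ norms at $s=1$ of both $\rho^{-1}\partial_s\Gamma_2$ and $\rho^{-1}b^{-1/2}\partial_s(\Gamma_1-\Gamma_2)$ by $C_0M^{1/2}$. This proves (12).

For the second inequality in (11), multiply $\Delta(\mathcal K_0u)^2\ge0$ by $\rho^2(1-s^2)/2$ and integrate by parts twice. ∎

**Lemma 5.** *For bounded slow $\rho$,*
$$
\|\rho Q\|\le\|\rho\mathcal K_0h\|+C_0\varepsilon\|\rho E^{1/2}e^{1/2}\|+C\kappa\|\rho e^{1/2}\|+C\|\rho Em\| .
$$
*In particular, $\|\rho_1Q\|\lesssim D$ and $\|\rho_2Q\|\lesssim\mathcal E$.*

*Proof.* Put $Q'=Q+\frac12|W|^2=-\phi_t-\sigma\bar V_1-\bar V\cdot W$. Since $\phi_t$ and $V$ are harmonic, (9) gives
$$
\Delta Q'=-2\operatorname{div}\Big(\sum_jW_j\nabla\bar V_j\Big)+O\big(E(m+\kappa|h|)\big).
$$
At the bottom, $\partial_zQ'=0$ and $\sum_jW_j\partial_z\bar V_j=0$. By (7) and (9), the surface value of $Q'$ is
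$$
u=-\bar P+\tfrac12|W|^2=h+O_0(\varepsilon^2E|h|)+O(\kappa e^{1/2}).
$$
The weighted energy estimate bounds $Q'-\mathcal K_\zeta u$ by the last three terms in the lemma.

Now apply (12) twice. For the pair $(\zeta,\bar\zeta)$, take $b=C\kappa^2/M$. For the pair $(\bar\zeta,0)$, take $b=C_0\varepsilon^2E$, with $1$ in place of $M$. The Jacobian of the flattening is $1+O_0(\varepsilon^2E)+O(\kappa)$, and $\|\rho|W|^2\|\lesssim\kappa\|\rho e^{1/2}\|$. The lemma follows. ∎

## 5. Virial estimates

**Lemma 6.** *On $[0,T']$,*
$$
\sup_t\|e^{1/2}\|\lesssim\delta+[\![D]\!], \tag{13}
$$
$$
[\![I_2]\!]\lesssim\delta'+e^{-\alpha R}[\![D]\!], \tag{14}
$$
$$
[\![I_1]\!]\lesssim\delta'+[\![\,\|w\|_{\mathbf X^{-20}}+I_2+\|m\|\,]\!] . \tag{15}
$$

*Proof.* Lemmas 3 and 5 give $\int|\mathcal S|\,dX\lesssim D^2$, which proves (13).

For a bounded weight $p(\xi)$ with $p'=\rho^2$, Lemma 3 gives
$$
\frac d{dt}\int p\,\tilde e=\int\rho^2(-\gamma_t\tilde e+f_1-\theta f_2)+\int p\,\mathcal S , \tag{16}
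$$
where $\gamma_t=c_0+O(\kappa)$ and $\theta=O(\kappa)$.

*Proof of (14).* Let $\rho=\operatorname{sech}(2\alpha(\xi-r))$ and $p=\int_{-\infty}^\xi\rho^2$. By (11),
$$
\|\rho\mathcal K_0h\|\,\|\rho W\|\le(1+C_0\alpha^2+C\kappa)\int\rho^2e .
$$
Since $c_0-1\ge\varepsilon^2/2$, we can fix $\hat\alpha$ so that $C_0\alpha^2\le(c_0-1)/4$. Insert (10) and Lemma 5 in (16), and use Young's inequality on the terms containing $E$. Allowing $r=r(t)$ with $|r'|\le1$, we obtain for small $\kappa$
$$
\frac d{dt}\int p\,\tilde e+\Big(\frac{c_0-1}2+r'\Big)\int\rho^2e\le C\int(p+\rho^2)E\,\big(e+m^2+|Q|_z^2\big). \tag{17}
$$
Take $r=R$ and multiply by $e^{2\alpha R}$. By (8), the right side becomes $O(e^{-2\alpha R}D^2)$. Integration in time gives (14).

*Proof of (15).* Use (16) with $p=p_1$, and use the first inequality in (11) in Lemma 5. By (8), the leading part of $\int p_1\mathcal S$ is at most $C_0(\varepsilon/\hat\alpha)I_1^2$. For small $\varepsilon$, and then small $\kappa$, we get
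$$
\frac d{dt}\int p_1\tilde e+\frac12I_1^2\lesssim\|\rho_1h\|_{H^{-1/2}}^2+\|m\|^2 .
$$
Interpolate $H^{-1/2}$ between $L^2$ and $H^{-20}$, and absorb the $L^2$ part.

The shear $(x,y)\mapsto(\xi,y)$ has uniformly bounded derivatives of every positive order, so it preserves Sobolev norms up to constants. The function $\rho_1e^{-\alpha\xi}$ is bounded with all its derivatives. Splitting $h=\chi h+(1-\chi)h$ therefore gives $\|\rho_1h\|_{H^{-20}}\lesssim\|w\|_{\mathbf X^{-20}}+I_2$. This proves (15). ∎

## 6. The linear equation in a weak norm

In this section, $F=O_\alpha(A)$ means $\|e^{\alpha\xi}F\|\lesssim A$. Terms of size $\kappa mE_+$ or $(1-\chi)mE_+$ are $O_\alpha(\mathcal E)$.

The definitions and (6) give
$$
W=\nabla\tilde\phi+(q_y\cdot\partial_q\Phi^q)\,\mathbf e_2,\qquad\tilde\phi_t=-Q-\bar V\cdot W-\tfrac12|W|^2-r_0 , \tag{18}
$$
where $r_0=-d_1\Phi^q_\xi+q_t\cdot\partial_q\Phi^q$. Since $\Phi^q$ is even in $\theta$,
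$$
q_y\cdot\partial_q\Phi^q=\sigma_y\Psi_2+O(\kappa mE_+),\qquad r_0=d_1\Psi_1+d_2\Psi_2+O(\kappa mE_+).
$$

The derivatives $k_y$ and $k_t$ are the means of $(\partial_y+\theta\partial_x)\tilde\phi$ and $(\partial_t+\gamma_t\partial_x)\tilde\phi$ over the rectangle. By (18) and Lemma 5,
$$
\chi k_y,\ \chi k_t=O_\alpha(\mathcal E).
$$
On each slice $y=\text{const}$, we have $\nabla_{x,z}\tilde\phi=(W_1,W_3)$. Poincaré's inequality on the rectangle and integration in $z$ show that $\tilde\phi-k$ and its surface trace, restricted to $R<\xi<R+1$, are $O_\alpha(I_2)$.

Next apply Hardy's inequality $\alpha\|e^{\alpha\xi}\phi^\sharp\|\le\|e^{\alpha\xi}\partial_\xi\phi^\sharp\|$ in the layer $z<-\frac12$, and integrate in $z$ again. Altogether,
$$
\phi^\sharp,\ w=O_\alpha(D),\qquad\chi W=\nabla\phi^\sharp+\sigma_y\Psi_2\,\mathbf e_2+O_\alpha(\mathcal E). \tag{19}
$$
The constants do not depend on $R$.

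**Lemma 7.** *We have $U_t=LU+F$, with $\|F\|_{\mathbf X^{-5}}\lesssim\mathcal E$ and $\|U(0)\|_{\mathbf X^{-5}}\lesssim\delta'$.*

*Proof.* Since $q(0)=0$ and $U(0)=w(0)$, the argument above gives $\|e^{\alpha\xi}U(0)\|\lesssim I_1(0)\lesssim\delta'$.

In view of (6), $L(0)g_1=0$ and $L(0)g_2=g_1$, we must show that
$$
w_t=Lw+(L-L(0))(\tilde\gamma g_1+\tilde\sigma g_2)-d_1g_1-d_2g_2+F . \tag{20}
$$
Here $L(0)$ acts for each fixed $y$, and $L-L(0)$ has only a first component.

*Second component.* Let $\omega=\tilde\phi|_{z=\zeta}$. The kinematic condition and (18) give, on the surface,
$$
(\partial_t+V_X\cdot\nabla)\omega=\tilde\phi_t+V\cdot\nabla\tilde\phi=\bar P+\tfrac12|W|^2-r_0-V_2\,q_y\cdot\partial_q\Phi^q .
$$
Here $\bar P=-\mathfrak ah+O(\kappa|h|)$, $V_2=O(\kappa)$, and $W_X\cdot\nabla\omega=O(|W|^2+\kappa mE_+)$. By (7),
$$
(\partial_t+\bar V_X\cdot\nabla)\omega=-\mathfrak ah-(d_1\Psi_1+d_2\Psi_2)|_{\zeta_0}+O(\kappa e^{1/2}+\kappa mE_+).
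$$
In the variables $(t,\xi,y)$, the operator on the left is $\partial_t-v\partial_\xi+\mathbf b\cdot\nabla$, with $\|\mathbf b\|_{W^{1,\infty}}\lesssim\kappa$.

Subtract $k$ from $\omega$ and multiply by $\chi$. The terms containing $k_t$, $k_y$ or $\chi'$ are $O_\alpha(\mathcal E)$, and $\|e^{\alpha\xi}\mathbf b\cdot\nabla w_2\|_{H^{-1}}\lesssim\kappa D$. This proves the second component of (20).

*First component.* Let $\bar N=(-\nabla\bar\zeta,1)$. We have
$$
\bar\zeta_t-\bar V\cdot\bar N|_{\bar\zeta}=(d_1g_1+d_2g_2)_1+O(\kappa mE),
$$
$$
\bar V\cdot N|_\zeta-\bar V\cdot\bar N|_{\bar\zeta}=\int_{\bar\zeta}^\zeta\operatorname{div}\bar V\,dz-\operatorname{div}_X\int_{\bar\zeta}^\zeta\bar V_X\,dz .
$$
Combine these with $\zeta_t=V\cdot N$, pass to $(t,\xi,y)$, and multiply by $\chi$. Up to an error $O(\mathcal E)$ in $e^{-\alpha\xi}H^{-1}$,
$$
\partial_tw_1=\partial_\xi(vw_1)+\chi\,W\cdot N-(d_1g_1+d_2g_2)_1 . \tag{21}
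$$

It remains to identify $\chi W\cdot N$. Take a test function $g(\xi,y)$ with $\|e^{-\alpha\xi}g\|_{H^5}\le1$. Let $g^*$ be its harmonic extension to $\Omega^*$, continued to $z<1$ with $\|e^{-\alpha\xi}g^*\|_{H^5}\lesssim1$. Then
$$
\Lambda=\sup_z\sum_{j\le3}|\nabla^jg^*|\qquad\text{satisfies}\qquad\|e^{-\alpha\xi}\Lambda\|_{L^2(\mathcal X)}\lesssim1 .
$$
View $g^*$ as a function of $(x,y,z)$ through $\xi=x-\gamma$. Both $\theta$ and $\zeta-\zeta_0(\xi)$ are $O(\kappa)$ in $W^{1,\infty}$. Therefore
$$
\Delta g^*=O(\kappa\Lambda)\ \text{in }\Omega_t,\qquad N\cdot\nabla g^*|_\zeta=Gg+O(\kappa\Lambda),
$$
and $g^\circ=g-g^*|_\zeta$ satisfies $|g^\circ|+|\nabla g^\circ|\lesssim\kappa\Lambda$. Also
$$
\operatorname{div}W=-\operatorname{div}\bar V=-\theta_y\Psi_1+O\big(\kappa E(m+|h|)\big).
$$
The divergence theorem and (19) now give
$$
\begin{aligned}
\int g\,\chi W\cdot N\,dX&=\int_{\Omega_t}\operatorname{div}\big((g^*+g^\circ)\chi W\big)\\
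&=\int_{\Omega_t}\big(\nabla\phi^\sharp\cdot\nabla g^*+\sigma_y\Psi_2\,\partial_yg^*-\theta_y\Psi_1g^*\big)+O(\mathcal E)\\
&=\int w_2\,Gg\,dX-\int_{\Omega^*}(\tilde\gamma_{yy}\Psi_1+\tilde\sigma_{yy}\Psi_2)\,g^*+O(\mathcal E).
\end{aligned}
$$
In the last step we integrated by parts. We also replaced $\Omega_t$ by $\Omega^*$ in the variables $(\xi,y,z)$, at a cost $O(\kappa\|m\|)$.

The function $\Psi=\tilde\gamma\Psi_1+\tilde\sigma\Psi_2$ on $\Omega^*$ has Laplacian $\tilde\gamma_{yy}\Psi_1+\tilde\sigma_{yy}\Psi_2$ and normal derivative $G(0)(\Psi|_{\zeta_0})$. By Green's formula,
$$
-\int_{\Omega^*}g^*\Delta\Psi=\int g\,(G-G(0))(\Psi|_{\zeta_0})\,dX .
$$
Thus $\chi W\cdot N=Gw_2+(G-G(0))(\Psi|_{\zeta_0})$, up to $O(\mathcal E)$ in $e^{-\alpha\xi}H^{-5}$. With (21), this proves (20). ∎

From now on, for functions of $y$, the symbols $O(D)$, $O(\mathcal E)$ and so on refer to the $L^2(\mathbb Y)$ norm. Put
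$$
\mathcal F=\mathcal E+\|U^s\|_{\mathbf X^{-20}}+\eta_0D .
$$
Lemmas 2 and 7, together with (14), give
$$
[\![\mathcal F]\!]\le C(\eta_0)\big(\delta'+(\kappa+e^{-\alpha R})[\![D]\!]\big)+\eta_0[\![D]\!] . \tag{22}
$$
They also give $a_t=\mathcal A(D_y)a+O(\mathcal E)$. Since $a=(\tilde\gamma,\tilde\sigma)+d$, we have $\|\partial_y^2a_1\|+\|\partial_ya_2\|\lesssim D$. Hence (4) and (6) imply
$$
\partial_ta_1=a_2+n_0\partial_y^2a_1+O(\mathcal F), \tag{23}
$$
$$
d_t=(d_2-d_1,\,-d_2)+O(\|a_{yy}\|+\mathcal E). \tag{24}
$$
Finally, $w=U^s+\sum_j\big((g_j(D_y)-g_j)a_j+g_jd_j\big)$, so
$$
\|w\|_{\mathbf X^{-20}}\lesssim\mathcal F+\|a_{yy}\|+\|d\| . \tag{25}
$$

## 7. The modulation system

The error $O(\mathcal E)$ in the equation for $a_2$ is only square integrable in time, which is not enough to bound $a_2$. We replace that equation by the conservation of energy.

### 7.1. Energy per unit length of crest

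Solutions of (1) satisfy
$$
\partial_t\Big(\tfrac12\zeta^2+\tfrac12\int_{-1}^\zeta|V|^2dz\Big)+\operatorname{div}_X\int_{-1}^\zeta\big(P+z+\tfrac12|V|^2\big)V_X\,dz=0 .
$$
Subtract the identity of Lemma 3 and integrate in $x$. This gives
$$
B_t+J_y=-\int\mathcal S\,dx , \tag{26}
$$
where
$$
B=\frac{\mathcal H(n\sigma)}n+\iint_{-1}^{\zeta}\bar V\cdot W\,dz\,dx+\iint_{\bar\zeta}^\zeta\sigma\bar V_1\,dz\,dx,
$$
$$
J=\iint_{-1}^\zeta\big((\sigma\bar V_1+\bar V\cdot W)V_2+Q\bar V_2\big)dz\,dx+\iint_{\bar\zeta}^\zeta\bar P\bar V_2\,dz\,dx .
$$
Every integrand contains a factor $O(E)$. The right side of (26) is $O(D^2)$ in $L^1(\mathbb Y)$, and hence in $L^2$ after applying $\pi$.

Put $\beta=\pi(B-\mathcal H(c_0))/\mathcal H'$. The formula for $B$ gives directly
$$
\|\beta-\tilde\sigma\|\lesssim\|e^{1/2}\|+\|q\|^2 . \tag{27}
$$

We need finer expansions of $B$ and $J$. Use (19), Green's formula on each slice, and the relation $\partial_z\Phi_0-\zeta_0'\partial_x\Phi_0=-c_0\zeta_0'$ at $z=\zeta_0$. The two integrals in $B$ then add up to
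$$
-c_0\int\zeta_0'w_2\,d\xi+c_0\int(c_0-v)w_1\,d\xi+O(\mathcal E)=\ell_0(w)+O(\mathcal E).
$$
Since $\mathcal H(n\sigma)/n$ is even in $\theta$, there are constants $b_1,b_2$ such that
$$
\beta=\tilde\sigma+\pi\ell(w)+\pi(b_1\theta^2+b_2\tilde\sigma^2)+O\big(\mathcal E+\||q|^3\|\big). \tag{28}
$$
Our normalization of $g_j(\eta)$ gives
$$
\tilde\sigma+\pi\ell(w)=\pi\ell(U)=a_2+\pi\ell(U^s)=a_2+O(\mathcal F). \tag{29}
$$

Since $\bar V_2=-\theta\bar V_1$, we also have
$$
J=-\theta\sigma\iint_{-1}^{\bar\zeta}\bar V_1^2\,dz\,dx-c_0\iint_{-1}^\zeta\Psi_1W_2\,dz\,dx+O(\kappa D).
$$
By (19), and because $\theta$ and $\zeta_y$ are $O(\kappa)$,
$$
\iint_{-1}^\zeta\Psi_1W_2=\sigma_y\iint_{-1}^{\zeta_0}\Psi_1\Psi_2+\partial_y\iint_{-1}^\zeta\Psi_1\phi^\sharp+O(\mathcal E).
$$
After applying $\pi$, the term containing $\phi^\sharp$ is $O(\eta_0D)$. By (4) and (26), there is a constant $b_3$ such that
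$$
\beta_t=\partial_y\Big(n_1\theta+n_2\sigma_y+b_3\pi(\theta\tilde\sigma)+O\big(\mathcal F+\||q|^3\|\big)\Big)+O(D^2). \tag{30}
$$

### 7.2. An entropy estimate

Put
$$
u_1=\partial_ya_1,\qquad u_2=\beta+\tfrac12(n_0-n_2)\,\partial_yu_1 .
$$
By (27), $\|u\|\lesssim\kappa$ and $\|u(0)\|\lesssim\delta'$, and
$$
\|q\|\lesssim\|u\|+\|d\|+\|e^{1/2}\| . \tag{31}
$$

**Lemma 8.** *We have*
$$
\sup_t\|u\|+[\![\,\|\partial_y^2a_1\|+\|\partial_ya_2\|\,]\!]\lesssim\delta'+[\![\mathcal F]\!]+\kappa^{1/2}[\![D]\!].
$$

*Proof.* On a circle, all $y$-derivatives in the statement vanish, and (26) gives $\partial_tu_2=O(D^2)$. Hence $\frac d{dt}\|u\|^2\lesssim\kappa D^2$, which suffices.

Let $\mathbb Y=\mathbb R$. We have $u_1=\theta+\partial_yd_1$. By (19) and the expansion of $B$, $u_2-\tilde\sigma$ is the sum of a band-limited $O(D)$ term and the projection of a smooth function of $q$ that vanishes to second order. Hence $\|u_y\|\lesssim D$ and
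$$
\theta=u_1+O(\mathcal F),\qquad\sigma_y=\partial_yu_2+O(\mathcal F).
$$
The inequality $\|F\|_\infty^2\le\|F\|\|F_y\|$ gives $\|q\|_\infty^2+\|u\|_\infty^2\lesssim\kappa D$. So cubic terms are $O(\kappa D)$, and $q$ may be replaced by $u$ in quadratic terms at the same cost. Now (28) and (29) give
$$
a_2=u_2-\tfrac12(n_0-n_2)\partial_yu_1-\pi(b_1u_1^2+b_2u_2^2)+O(\mathcal F). \tag{32}
$$
Insert these relations in (23) and (30), and use (5). We obtain
$$
\begin{aligned}
\partial_tu_1&=\partial_y\big(u_2+\lambda_2\partial_yu_1-\pi(b_1u_1^2+b_2u_2^2)+O(\mathcal F)\big),\\
\partial_tu_2&=\partial_y\big(\lambda_1^2u_1+\lambda_2\partial_yu_2+b_3\pi(u_1u_2)+O(\mathcal F)\big)+O(D^2).
\end{aligned}
$$
All terms here are band-limited.

Consider
$$
H=\int\big(\tfrac12\lambda_1^2u_1^2+\tfrac12u_2^2+\nu u_2^3\big)dy\approx\|u\|^2 .
$$
Since $\pi u=u$, the cubic terms with one derivative in $dH/dt$ add up to
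$$
\big(\lambda_1^2b_2+\tfrac12b_3+3\nu\lambda_1^2\big)\int u_2^2\,\partial_yu_1\,dy .
$$
Choose $\nu$ so that this vanishes. After one integration by parts, the remaining contributions of $\nu u_2^3$ are bounded by
$$
C\|u\|_\infty\|u_y\|\big(\|u_y\|+\|u\|_\infty\|u\|+\mathcal F\big)+C\kappa D^2\lesssim\kappa\big(\|u_y\|^2+\mathcal F^2+D^2\big).
$$
Therefore, for some $c'>0$,
$$
\frac{dH}{dt}+c'\|u_y\|^2\lesssim\mathcal F^2+\kappa D^2 .
$$
Integrate in time. Finally, $\partial_y^2a_1=\partial_yu_1$, and $\|\partial_ya_2\|\lesssim\|u_y\|+\mathcal F$ by (32). ∎

## 8. Proof of Theorem 1

Let $\mathcal R=\delta'+[\![\mathcal F]\!]+\kappa^{1/2}[\![D]\!]$. The linear part of (24) is exponentially stable, and $\|d(0)\|\lesssim\delta'$. Lemma 8 therefore gives
$$
\sup_t\|d\|+[\![\,\|d\|\,]\!]\lesssim\mathcal R .
$$
Since $\|m\|\lesssim\|\partial_y^2a_1\|+\|\partial_ya_2\|+\|d\|$, we get $[\![\,\|m\|\,]\!]\lesssim\mathcal R$. Then (25) and (15) give $[\![D]\!]\lesssim\mathcal R$. By (22),
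$$
[\![D]\!]\le C(\eta_0)\,\delta'+\Big(C\eta_0+C(\eta_0)(e^{-\alpha R}+\kappa)+C\kappa^{1/2}\Big)[\![D]\!] .
$$
Choose $\eta_0$, then $R$, then $\kappa$, so that the coefficient in parentheses is at most $\frac12$. These choices are independent of $M$ and $T'$.

It follows that $[\![D]\!]+\mathcal R\le C_1\delta$. By (13), (31) and Lemma 8,
$$
\sup_{[0,T']}\mathcal N\le C_2\delta ,
$$
with $C_1,C_2$ independent of $M$ and $T'$. After enlarging $C_2$, we also have $\mathcal N(0)\le C_2\delta$ directly from the definitions.

Take $\delta_0=\kappa^6/(2C_2)$. By (H), the bootstrap assumption then holds at $t=0$ and improves by a factor of two. By continuity, the solution of (6) and the estimates extend to $[0,T)$. Since $E\lesssim\rho_1^2$, this proves (i).

Now let $T=\infty$. Use (17) with $r(t)=r_1-\frac14(c_0-1)(t-t_1)$. Its right side is at most $CD^2$, uniformly in $r_1$. Hence for $t\ge t_1$,
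$$
\int p\,\tilde e\,(t)\le\int p\,\tilde e\,(t_1)+C\int_{t_1}^\infty D^2\,dt' .
$$
Choosing first $t_1$ and then $r_1$ large makes the right side arbitrarily small. For large $t$, the region $\xi>-(c_0-1)t/8$ lies in $\xi>r(t)$, where $p\gtrsim1$. This proves the first limit in (ii).

By (6) and (24), the functions $\|q_y\|^2$ and $\|d\|^2$ and their time derivatives are $O(D^2)$, hence integrable. So both functions tend to zero. This gives $\|\gamma_t-\sigma\|_\infty\to0$ and, on $\mathbb R$, $\|q\|_\infty^2\le\|q\|\|q_y\|\to0$.

On a circle, $\pi B$ converges by (26), and $\pi B-\mathcal H(\sigma)\to0$ by the first limit. Since $\mathcal H'\ne0$, $\sigma$ converges. ∎

## Appendix. Proof of (3)

By Theorem RS, (3) holds near $\eta=0$. By continuity, it suffices to show that for small $\varepsilon$, $L(\eta)$ has no eigenvalue $\lambda\in i\mathbb R$ when $0<|\eta|\le K\varepsilon^2$. We use the KP-II limit, as in [RS].

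In this appendix constants are independent of $\varepsilon$. Norms carry the weight $e^{\alpha x}$, or $e^{-\alpha x}$ for test functions $\omega'$. Let $(Z,\omega)$ be an eigenfunction with $\lambda\in i\mathbb R$.

**Step 1: $|\lambda|\lesssim1$.** Let $\Psi=e^{i\eta y}\omega^\eta$, $W=\nabla\Psi$, and $Q=-\lambda\Psi-(\nabla\Phi_0-c_0\mathbf e_1)\cdot W$. Then $Q=\mathfrak aZe^{i\eta y}$ on the surface. With $e=\frac12|Z|^2+\frac12|W|_z^2$, the linearized form of Lemma 3 is
$$
\partial_x\Big(-c_0e+\operatorname{Re}\int Q\,\overline{W_1}\,dz+O(\varepsilon^2e)\Big)=O(\varepsilon^2e).
$$
Integrating against $e^{2\alpha x}$ gives $\|e^{1/2}\|\lesssim\|Q\|$. As in Lemma 5, $\|Q\|\lesssim\|Z\|_{H^{-1/2}}+\varepsilon\|e^{1/2}\|$. By interpolation, $\|e^{1/2}\|\lesssim\|Z\|_{H^{-1}}$.

On the other hand, $\lambda Z=(vZ)_x+G(\eta)\omega$ gives $|\lambda|\|Z\|_{H^{-1}}\lesssim\|e^{1/2}\|$. Hence $|\lambda|\lesssim1$.

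**Step 2: $|\lambda|\lesssim\varepsilon^3$.** Eliminating $Z$ gives
$$
\mathcal P\omega:=(\lambda-\partial_xv)\,\mathfrak a^{-1}(\lambda-v\partial_x)\omega+G(\eta)\omega=0 .
$$
Write $\mathcal P=\mathsf p(D_x)+\mathcal B$, where
$$
\mathsf p(k)=(\lambda-ic_0k)^2+\sqrt{k^2+\eta^2}\tanh\sqrt{k^2+\eta^2},\qquad\operatorname{Im}k=\alpha .
$$
With $A$ the matrix of Lemma 4 for $\zeta_0$,
$$
\big\langle(G-G_{\rm flat})\omega,\omega'\big\rangle=\int(A-\mathrm{Id})\nabla\mathcal K_{\zeta_0}\omega\cdot\nabla\mathcal K_0\omega' . \tag{33}
$$
Comparison with the extension that is constant in $s$ gives $\|\nabla\mathcal K\omega\|\lesssim\|\omega_x\|$. Hence
$$
|\langle\mathcal B\omega,\omega'\rangle|\lesssim\varepsilon^2\big(\|\omega_x\|+|\lambda|\|\omega\|\big)\big(\|\omega'_x\|+|\lambda|\|\omega'\|\big).
$$
It therefore suffices to show that $|\mathsf p|\gg\varepsilon^2(|k|+|\lambda|)^2$, uniformly in $k$, as $\varepsilon\to0$ and $|\lambda|/\varepsilon^3\to\infty$.

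Up to $O(\eta^2)=O(\varepsilon^2|k|^2)$, $\mathsf p$ is the product of the factors $\lambda-ic_0k\pm i\varpi(k)$, where $\varpi=k(\tanh k/k)^{1/2}$. The claim is clear if $|k|$ is large or $|\lambda|\ge10|k|$.

Otherwise, the larger factor is $\gtrsim|k|$, and we need both factors to be $\gg\varepsilon^2|k|$. For real $k$ we have $1-|\varpi'(k)|\gtrsim\min(1,k^2)$, so both factors have real part $\gtrsim\alpha|k|^2$. This suffices if $|k|\gg\varepsilon$. If $|k|\lesssim\varepsilon$, one factor is $\lambda+O(\varepsilon^3)$ and the other has real part at least $\alpha$, which also suffices.

**Step 3: the KP-II limit.** Use the variable $\varepsilon x$, and put $\lambda=\varepsilon^3\hat\lambda$ and $\eta^2=\varepsilon^4\tau$. By [PS, Theorem 5.1], $\varepsilon^{-2}\zeta_0$ and $\varepsilon^{-2}(c_0-v)$ converge with their derivatives to $\Theta=\operatorname{sech}^2(\sqrt3x/2)$. Also $\mathfrak a=1+O(\varepsilon^4)$.

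The rescaled symbol $\varepsilon^{-4}\mathsf p$ converges locally uniformly to
$$
\mathsf p_0=-k^2-k^4/3-2i\hat\lambda k+\tau .
$$
For $\hat\lambda\in i\mathbb R$ and $\tau\ge0$, we have $\operatorname{Im}(\mathsf p_0/k)<0$ on $\operatorname{Im}k=\hat\alpha$. For large $|k|$, we have $|k|^2/|\varepsilon^{-4}\mathsf p|\lesssim\varepsilon^2+|k|^{-2}$. So the inverse multipliers converge in norm from $H^{-1}$ to $H^1$.

By Step 2, $\varepsilon^{-4}\mathcal B:H^1\to H^{-1}$ is uniformly bounded. In (33), use
$$
\|\mathcal K_{\zeta_0}\omega-\omega\|\lesssim\varepsilon\|\omega\|_{H^1},\qquad \|\mathcal K_0\omega'-\omega'\|_{H^1}\lesssim\varepsilon^2\|\omega'\|_{H^3},
$$
and integrate by parts once in $x$. This shows that $\varepsilon^{-4}(G-G_{\rm flat})\to-\partial_x\Theta\partial_x$ in norm from $H^1$ to $H^{-3}$. Hence $\varepsilon^{-4}\mathcal B\to-3\partial_x\Theta\partial_x$ in the same norm, and
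$$
\mathsf p(D_x)^{-1}\mathcal P\to\mathcal T=1-3\,\mathsf p_0(D_x)^{-1}\partial_x\Theta\partial_x
$$
in operator norm on $H^1$. These operators are holomorphic in $(\hat\lambda,\tau)$, and the convergence is uniform near compact subsets of $i\mathbb R\times[0,K^2]$.

The operator $\mathcal T$ is a compact perturbation of the identity, and $\mathcal T\omega=0$ is the linearized KP-II eigenvalue problem for $\omega_x$. We use the following facts from [PW] and [M1, §§2–3]:

- On $i\mathbb R\times[0,\infty)$, the kernel is nontrivial only at $(\hat\lambda,\tau)=(0,0)$.
- At that point the eigenvalue is geometrically simple and algebraically double.
- It splits into $\pm i\nu_1\sqrt\tau-\nu_2\tau+O(\tau^{3/2})$, with $\nu_1,\nu_2>0$.

The first fact excludes imaginary eigenvalues outside any fixed neighbourhood of $(0,0)$, once $\varepsilon$ is small.

Near $(0,0)$, Lyapunov–Schmidt reduction and Weierstrass preparation identify the eigenvalues with the roots of
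$$
\hat\lambda^2+s_\varepsilon(\tau)\hat\lambda+t_\varepsilon(\tau).
$$
The coefficients are holomorphic, real for real $\tau$, and converge uniformly to $2\nu_2\tau+O(\tau^2)$ and $\nu_1^2\tau+O(\tau^2)$.

For small $\eta\neq0$, the eigenvalues $\lambda(\pm\eta)$ are distinct, and both tend to zero with $\eta$. So $s_\varepsilon(0)=t_\varepsilon(0)=0$. By Cauchy's estimates, $s_\varepsilon(\tau)/\tau$ and $t_\varepsilon(\tau)/\tau$ are positive on an interval $0<\tau\le\tau_0$ independent of $\varepsilon$. Both roots have negative real part there. This proves (3). ∎

## References

Theorem numbers in [PS] and [RS] refer to the arXiv versions.

- [BCM] J. Bae, S. Cuccagna, M. Maeda, *Conditional asymptotic stability of solitary waves of the Euler–Poisson system on the line*, arXiv:2603.05334.
- [Be] J. T. Beale, *The existence of solitary water waves*, Comm. Pure Appl. Math. 30 (1977).
- [Bu] B. Buffoni, *Existence and conditional energetic stability of capillary-gravity solitary water waves by minimisation*, Arch. Ration. Mech. Anal. 173 (2004).
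- [Da] C. M. Dafermos, *The second law of thermodynamics and stability*, Arch. Ration. Mech. Anal. 70 (1979).
- [GW] M. D. Groves, E. Wahlén, *On the existence and conditional energetic stability of solitary water waves with weak surface tension*, C. R. Math. 348 (2010).
- [La] D. Lannes, *Well-posedness of the water-waves equations*, J. Amer. Math. Soc. 18 (2005).
- [MM] Y. Martel, F. Merle, *Asymptotic stability of solitons for subcritical generalized KdV equations*, Arch. Ration. Mech. Anal. 157 (2001).
- [Mi] A. Mielke, *On the energetic stability of solitary water waves*, Philos. Trans. Roy. Soc. London A 360 (2002).
- [M1] T. Mizumachi, *Stability of line solitons for the KP-II equation in $\mathbb R^2$*, Mem. Amer. Math. Soc. no. 1125 (2015).
- [M2] T. Mizumachi, *Stability of line solitons for the KP-II equation in $\mathbb R^2$, II*, Proc. Roy. Soc. Edinburgh A 148 (2018).
- [MPQ] T. Mizumachi, R. L. Pego, J. R. Quintero, *Asymptotic stability of solitary waves in the Benney–Luke model of water waves*, arXiv:1202.0450.
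- [MS] T. Mizumachi, Y. Shimabukuro, *Stability of Benney–Luke line solitary waves in 2D*, arXiv:1904.01142.
- [PS] R. L. Pego, S.-M. Sun, *Asymptotic linear stability of solitary water waves*, Arch. Ration. Mech. Anal. 222 (2016); arXiv:1009.0494.
- [PW] R. L. Pego, M. I. Weinstein, *Asymptotic stability of solitary waves*, Comm. Math. Phys. 164 (1994).
- [RS] F. Rousset, C. Sun, *Transverse linear stability of one-dimensional solitary gravity water waves*, arXiv:2402.11115.
- [RS2] F. Rousset, C. Sun, *Transverse asymptotic stability of line solitary waves for the ionic Euler–Poisson system*, preprint (2025).
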